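\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\bQ}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Nm}{\operatorname{Nm}}
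\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sn}{\smallskip\noindent}

\title{A Hermite--Minkowski theorem for\\ finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a discriminant to a finitely generated field of characteristic zero
by counting small integral pluricanonical forms. In every transcendence degree,
only finitely many fields of general type have bounded degree and discriminant.
In transcendence degree at most two, and for function fields of canonically
polarized manifolds, we show that the discriminant bounds the degree, so that a
bound on the discriminant alone gives finiteness. As an application, we obtain a
finiteness theorem for open subgroups of absolute Galois groups.
\end{abstract}

\section{Introduction}

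Only finitely many number fields have discriminant below a given bound.
This theorem has two halves: Hermite's finiteness theorem for fields of a given
degree, and Minkowski's inequality, which bounds the degree in terms of the
discriminant. Harada and Hiranouchi \cite{HH} carried a Galois-theoretic form of
it to higher dimension, by showing that an arithmetic scheme dominant over $\bZ$
has finitely many \'etale coverings of each degree. In that form the base, the
degree and the ramification locus are all fixed. This paper treats the original
form, in which none of them is fixed.

Let $K$ be a finitely generated field of transcendence degree $d$ over $\bQ$.
Let $F$ be the algebraic closure of $\bQ$ in $K$, and $X$ a smooth projective
variety over $F$ with function field $K$. Put
$$
 v(K)=\limsup_{m\to\infty}\frac{d!}{m^d}\dim_F H^0(X,mK_X),\qquad
 \deg K=[F:\bQ]\,v(K).
$$
The field $K$ is {\it of general type} if $v(K)>0$. Let $R_m(K)$ be the group of
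$m$-canonical forms which are integral on all models of $K$ over $\bZ$
(Def.~\ref{def:disc}). For $t>0$, we define the {\it logarithmic discriminant}
$$
 \delta_t(K)=\limsup_{m\to\infty}\frac{(d+1)!}{m^{d+1}}\log\#
 \Bigl\{\eta\in R_m(K)\Bigm|
 \int_{X_\sigma}|\eta|^{2/m}\le t\,v(K)\text{ for all }\sigma\Bigr\},
$$
where $\sigma$ runs through the embeddings $F\to\bC$. This number depends only on
the abstract field $K$; the parameter $t$ normalizes the measure at infinity.
If $d=0$, then $R_m(K)$ is the $m$-th power of the inverse different,
$\deg K=[K:\bQ]$, and $\delta_1(K)=\log|D_K|$.
Our main result is the following.

\begin{main}[Th.\ \ref{thm:main}]
For each $d\ge1$ there is a constant $t_d$ with the following property.
Let $t>t_d$ and $C>0$. Up to isomorphism, only finitely many fields $K$ of
transcendence degree $d$ satisfy $\delta_t(K)\le C$ and one of these conditions:

\sn
$(\mathrm{i})$ $d\le2$ and $K$ is of general type.

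\sn
$(\mathrm{ii})$ $X$ can be chosen with $K_X$ ample.
\end{main}

Thus (i) concerns all curves and surfaces of general type over all number fields
at once, and distinguishes their twisted forms. Like the classical theorem, this
one has two halves. The analogue of Hermite's half holds for all fields of
general type.

\begin{main}[Th.\ \ref{thm:hermite}]
For any $d\ge1$ and $t,C>0$, there are up to isomorphism only finitely many
fields $K$ of general type and transcendence degree $d$ with $\deg K\le C$ and
$\delta_t(K)\le C$.
\end{main}

\begin{main}[Th.\ \ref{thm:minkowski}]
There is a constant $c_d>0$ such that, for $t\ge t_d$ and $K$ as in
$(\mathrm{i})$ or $(\mathrm{ii})$,
$$
 \delta_t(K)\ \ge\ c_d\,v(K)\bigl([F:\bQ]\log(t/t_d)+2\log|D_F|\bigr).
$$
\end{main}

The point of this inequality is that $t_d$ depends on $d$ only. We do not prove
it for all fields of general type when $d\ge3$. What is missing there is a purely
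geometric statement (Rem.~\ref{rem:open}).

For curves, the closest earlier results are the positivity and finiteness
theorems of Faltings \cite{Fa1,Fa2}, Bost's lower bound for the Faltings height
\cite{Bo}, and Yuan's arithmetic bigness theorem \cite{Yu}. In higher dimension,
Odaka \cite{Od} and Andreasson--Berman \cite{AB} study related heights, defined
by intersection numbers on models. The integrals in the definition of $\delta_t$
are those of Narasimhan--Simha \cite{NS}.

To prove the inequality, we show that Wronskians of high order turn any system of
large integral forms into a smaller one. The use of Wronskians for positivity goes
back to Arakelov \cite{Ar}, our archimedean estimate is a version in several
variables of the Pl\"ucker formulas, and the way in which a bound improves itself
is modelled on Viehweg's proof of weak positivity \cite{Vi}. The process can be
iterated if $K$ has a projective model whose Gauss map is positive enough. For a
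surface, the long chains of $(-2)$-curves obstruct this in uniformly bounded
degree, and we use a model between the minimal and the canonical one. The analogue
of Hermite's theorem rests on birational boundedness, semistable reduction and a
positivity theorem of Koll\'ar. It also needs a local argument showing that
$\delta_t$ detects the ramification of a twist.
Section~\ref{sec:app} gives the application to Galois groups.

Throughout, $K$, $F$, $X$ and $d\ge1$ are as above, and $K$ is of general type.
We write $v=v(K)$, $P_m(K)=H^0(X,mK_X)$, and $K_L=K\otimes_FL$ for an algebraic
extension $L/F$. The different and the discriminant of $F$ are $\fd_F$ and $D_F$.
Divisors on different birational models are compared after pull-back to a common
model. For $\eta=f\,(dz_1\wedge\dots\wedge dz_d)^{\otimes m}$ we put
$|\eta|^{2/m}=|f|^{2/m}d\mu$, where
$d\mu=\prod_a\frac{i}{2\pi}dz_a\wedge d\bar z_a$.

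\section{Discriminants of finitely generated fields}

The purpose of this section is to bound $\delta_t(K)$ from below in terms of a
finite family of forms (Prop.~\ref{prop:count}).

\begin{definition}\label{def:disc}
A {\it vertical prime} of $K$ is the local ring $\cO$, at a generic point of a
closed fiber, of a normal scheme of finite type over $\bZ$ with function field
$K$. Its dualizing module $\omega_{\cO/\bZ}=\fd_F^{-1}\omega_{\cO/\cO_F}$ is a
lattice in the line $\Omega^d_{K/\bQ}$. We put
$$
 R_m(K)=\{\eta\in P_m(K)\mid \eta\in\omega_{\cO/\bZ}^{\otimes m}
 \text{ for every vertical prime }\cO\}.
$$
\end{definition}

The number $\delta_t(K)$ is finite. Indeed, $R_m(K)\subset H^0(\cX,\cL^m)$ for a
fixed line bundle $\cL$ on a normal projective model $\cX$ of $X$. By the mean
value inequality, the forms being counted have supremum norm $e^{O(m)}$. So
$\delta_t(K)$ is at most the arithmetic volume of a hermitian line bundle.

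We also need a notion of integrality which is insensitive to base change. For a
finite extension $L/F$, a vertical prime $\cO'$ of $K_L$ is called {\it smooth}
if its ramification index over $\cO_L$ is $1$. It is then a localization of a
smooth $\cO_L$-algebra, and $\omega_{\cO'/\cO_L}=\Omega^d_{\cO'/\cO_L}$. By Epp's
theorem \cite{Ep}, all vertical primes of $K_L$ above a given one of $K$ are
smooth once $L$ is large enough.

\begin{definition}
A form $\eta\in P_m(K)$ is {\it stable} if
$\eta\in(\Omega^d_{\cO'/\cO_L})^{\otimes m}$ for every finite extension $L/F$ and
every smooth vertical prime $\cO'$ of $K_L$.
\end{definition}

Stability is preserved by sums, products and Galois conjugation. It does not
depend on the number field of definition, so it makes sense over $\Qb$.

\begin{lemma}\label{lem:compare}
Let $\cO$ be a vertical prime of $K$ with ramification index $e$ over a prime
$\fp$ of $F$, and let $\pi\in F$ be a uniformizer at $\fp$. If $L$ contains
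$\varpi=\pi^{1/e}$ and $\cO'$ is a smooth vertical prime of $K_L$ above $\cO$,
then
$$
 \Omega^d_{\cO'/\cO_L}\subset\varpi^{e-1}\,\omega_{\cO/\cO_F}\,\cO'.
$$
In particular, $\fd_F^{-m}\eta\subset R_m(K)$ for every stable $\eta\in P_m(K)$.
\end{lemma}
\begin{proof}
Transitivity of dualizing modules gives
$\omega_{\cO'/\cO_L}=\fd_{L/F}\,\fd_{\cO'/\cO}^{-1}\,\omega_{\cO/\cO_F}$.
Put $L_1=F(\varpi)$ and $\cO_1=\cO'\cap K_{L_1}$. Since
$\cO_1\otimes_{\cO_{L_1}}\cO_L$ is an order of $K_L$, the different
$\fd_{\cO'/\cO_1}$ divides $\fd_{L/L_1}$. Above $\fp$ we have
$\fd_{L_1/F}=(e\varpi^{e-1})$. If $y$ is a uniformizer of $\cO$, then $\varpi/y$
generates $K_{L_1}/K$ and its $e$-th power is a unit of $\cO$. Hence
$\fd_{\cO_1/\cO}$ divides $e$, and the inclusion follows.
\end{proof}

\begin{lemma}\label{lem:denominator}
Let $Y$ be a smooth projective variety over $\Qb$ with a simple normal crossing
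divisor $D$. Let $\cL$ be an invertible quotient of $\Omega^d_Y(\log D)$, and
$\xi\in H^0(Y,\cL^m)$. There is an integer $c>0$ such that $c\,\xi|_V$ is stable
for every smooth projective $d$-dimensional variety $V\subset Y\smallsetminus D$
for which $\Omega^d_Y|_V\to\Omega^d_V$ factors through $\cL|_V$.
In particular, every element of $P_m(K)$ has a stable multiple by a positive
integer.
\end{lemma}
\begin{proof}
Cover $Y$ by finitely many affine sets $Y_j=\{z_j\ne0\}$, where the $z_j$ are
sections of one very ample line bundle. We may assume that $\Omega^1_Y(\log D)$
is generated on $Y_j$ by finitely many forms $df$ and $du/u$, with
$f,u\in\cO(Y_j)$ and $u$ invertible outside $D$. On $Y_j$ the section $\xi$ is a
polynomial in these forms with coefficients in $\cO(Y_j)$. The $z_i$ define a
finite morphism, so every element of $\cO(Y_j)$ has a positive integer multiple
which is integral over $\bZ[(z_i/z_j)_i]$.

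Let $\cO'$ be a smooth vertical prime of the function field of $V$, over a number
field $L$ of definition for all these data. Choose $j$ so that all $z_i/z_j$ lie
in $\cO'$. After multiplication by an integer independent of $V$ and $\cO'$, the
coefficients and the functions $f$ lie in $\cO'$. Each $u$ is the product of an
element of $L$ and a unit of $\cO'$, so $du/u\in\Omega^1_{\cO'/\cO_L}$. This
proves the first assertion. The second is the case $V=Y$.
\end{proof}

\begin{definition}
A {\it system of degree $m$} for $K$ is a finite family $s=(s_i)$ in $P_m(K)$,
not all zero. It is {\it stable} if all $s_i$ are. We put
$|s|^2=\sum_i|s_i|^2$ and
$$
 a(s)=\frac1{[F:\bQ]}\sum_{\sigma:F\to\bC}\log\int_{X_\sigma}|s|^{2/m}.
$$
Take a smooth projective model $Z$ on which $s$ defines a morphism, and let $M$
be the pull-back of the hyperplane class. We call $M$ the {\it free part} of $s$,
and put $P(s)=M/m$ and $\nu(s)=P(s)^d$. We regard $H^0(Z,kM)$ as a subspace of
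$P_{km}(K)$. Note that $\nu(s)\le v$.
\end{definition}

\begin{lemma}\label{lem:saturate}
There is a finite set of stable forms $g\in H^0(Z,j_gM)$ such that, for large
$k$, the products $g\,s_{i_1}\cdots s_{i_{k-j_g}}$ span $H^0(Z,kM)$. They form a
system $s^{(k)}$ of degree $km$ with $|s^{(k)}|\le C|s|^k$, where $C$ is
independent of $k$. In particular, $a(s^{(k)})\le a(s)+O(1/k)$.
\end{lemma}
\begin{proof}
The module $\bigoplus_{k\ge0}H^0(Z,kM)$ is finite over the polynomial ring in the
$s_i$. Choose homogeneous generators $g$, and make them stable by
Lemma~\ref{lem:denominator}. The functions $|g|/|s|^{j_g}$ are continuous on the
compact spaces $Z_\sigma(\bC)$, and $|s^{(k)}|^2=\sum_g|g|^2|s|^{2(k-j_g)}$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $s$ be a system of degree $m$, and $\fa$ a fractional ideal of $F$ with
$\fa s_i\subset R_m(K)$ for all $i$. Then
$$
 \delta_t(K)\ge(d+1)\,\nu(s)
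 \Bigl(\frac{[F:\bQ]}2\bigl(\log(tv)-a(s)\bigr)-\frac1m\log N\fa\Bigr).
$$
\end{proposition}
\begin{proof}
We may assume $\nu(s)>0$. Choose a basis $\eta_1,\dots,\eta_N$ of $H^0(Z,kM)$
among the members of $s^{(k)}$. Then $N\sim\nu(s)(km)^d/d!$, and
$\fb\fa^k\eta_i\subset R_{km}(K)$ for a nonzero ideal $\fb$ independent of $k$.
Put $I_\sigma=\int_{X_\sigma}|s|^{2/m}$. A form $\sum x_i\eta_i$ is counted in
the definition of $\delta_t(K)$ if
$$
 x_i\in\fb\fa^k,\qquad|\sigma x_i|\le(CN)^{-1}(tv/I_\sigma)^{km/2}
 \quad\text{for all }i,\sigma.
$$
A symmetric convex body in $\mathbb{R}^n$ contains at least
$2^{-n}\,\mathrm{volume}/\mathrm{covolume}$ points of a lattice. So the logarithm
of the number of choices for each $x_i$ is at least
$$
 \frac{km}2[F:\bQ]\bigl(\log(tv)-a(s)\bigr)-k\log N\fa-O(\log k).
$$
Multiply by $N(d+1)!/(km)^{d+1}$ and let $k\to\infty$.
\end{proof}

Let $L/F$ have degree $e$, and let $s=(s_1,\dots,s_l)$ be a system of degree $m$
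for $K_L$. We denote by $\Nm s$ the family of coefficients of the polynomial
$\prod_\tau\sum_i z_i\,\tau(s_i)$ in $z_1,\dots,z_l$, where $\tau$ runs through
the $F$-embeddings of $L$ into $\Qb$. It is a system of degree $me$ for $K$.

\begin{lemma}\label{lem:norm}
We have $a(\Nm s)\le a(s)+(\log l)/m$. If $s$ defines a generically finite map,
then $\nu(\Nm s)\ge(me)^{-d}$.
\end{lemma}
\begin{proof}
We have $|\Nm s|\le l^{e/2}\prod_\tau|\tau s|$, so the first assertion follows
from H\"older's inequality. A product of linear forms determines its factors up
to order and scalars. Hence $\Nm s$ defines a generically finite map if $s$ does,
and its free part has self-intersection at least $1$.
\end{proof}

\section{Wronskians of pluricanonical forms}

For $j\ge0$ put
$$
 n_j=\binom{j+d-1}{d-1},\qquad r_j=\binom{j+d}{d},\qquad b_j=\frac{j\,r_j}{d+1}.
$$
The bundle of $n$-jets of a line bundle $\cL$ on $X$ has rank $r_n$ and
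determinant $\cL^{r_n}\otimes\omega_X^{b_n}$. Thus $r_n$ sections of $\cL$ have a
{\it Wronskian} $W_n$, which is a section of this determinant. If the sections are
written as functions $f_i$ in \'etale coordinates, it is
$\det(\partial^\beta f_i/\beta!)_{|\beta|\le n,\ i}$.

Let $s$ be a system of degree $m$. We denote by $W_ns$ the family of Wronskians
of its subfamilies with $r_n$ members. If it is not zero, it is a system of degree
$$
 N_n=r_nm+b_n.
$$
If $s$ is stable, then so is $W_ns$. Indeed, a smooth vertical prime has \'etale
coordinates over $\cO_L$, and the operators $\partial^\beta/\beta!$ preserve it.
The next proposition is the corresponding estimate at infinity.

\begin{proposition}\label{prop:wronskian}
Suppose that $1\le n\le m$ and $W_ns\ne0$. Put $\lambda=b_n/N_n$. Then
$$
 a(W_ns)\le(1-\lambda)\,a(s)+\lambda\log\bigl((41m/n)^d\,v\bigr).
$$
\end{proposition}
\begin{proof}
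Fix $\sigma$, and work on the dense open subset of $X_\sigma$ where $s$ generates
$n$-jets. In local coordinates, $s$ is a holomorphic map $f$ to a hermitian vector
space. Let $E_j$ be the span of the vectors $\partial^\beta f/\beta!$ with
$|\beta|\le j$, and let $D_j$ be their Gram determinant. By the Cauchy--Binet
formula, $D_j=|W_js|^2$. For $|\beta|=j$, let $w_\beta$ be the component of
$\partial^\beta f/\beta!$ orthogonal to $E_{j-1}$. The Gram determinant of these
vectors is $D_j/D_{j-1}$, where $D_{-1}=1$. Put
$$
 g_j=(D_j/D_{j-1})^{1/n_j}.
$$
Then $g_0=|s|^2$. Moreover $g_j$ transforms like the squared modulus of a form of
degree $m+j/d$, so $(g_{j+1}/g_j)^d\,d\mu$ is independent of the coordinates.

Let $j<n$, and let $\Theta$ be the complex Hessian of $\log D_j$. We claim that
\begin{equation}\label{eq:curvature}
 (\det\Theta)^{1/d}\ \ge\ \frac{r_j(j+d)}d\cdot\frac{g_{j+1}}{g_j}.
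\end{equation}
After a linear change of coordinates of determinant $1$, we may assume that
$\Theta$ is scalar at the given point, so that $(\det\Theta)^{1/d}=\tr\Theta/d$.
(The form $\Theta$ is positive definite by the formula which follows.) By the
curvature formula for a subbundle of a trivial bundle, $\Theta(\xi,\xi)$ is the
squared Hilbert--Schmidt norm of the second fundamental form $B_\xi$ of $E_j$. In
the $a$-th coordinate direction, $B_a$ kills $E_{j-1}$ and sends $w_\beta$ to
$(\beta_a+1)w_{\beta+e_a}$ for $|\beta|=j$.

Order the multi-indices of each degree lexicographically. Let $\rho_\beta$ be the
squared length of the component of $w_\beta$ orthogonal to its predecessors. Then
$g_j$ is the geometric mean of the $\rho_\beta$ with $|\beta|=j$. Adding $e_a$
preserves the order. Evaluating $B_a$ on the Gram--Schmidt basis, we therefore get
$$
 \tr\Theta\ge\sum_{|\beta|=j}\ \sum_{a=1}^d(\beta_a+1)^2\,
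 \frac{\rho_{\beta+e_a}}{\rho_\beta}.
$$
Give the pair $(\beta,a)$ the probability $(\beta_a+1)/(n_j(j+d))$. Then $\beta$
is uniformly distributed in degree $j$, and $\beta+e_a$ is uniformly distributed
in degree $j+1$. By convexity of $x\log x$, the expectation of $\log(\beta_a+1)$
is at least $\log((j+d)/d)$. The inequality of arithmetic and geometric means gives
$$
 \tr\Theta\ge n_j(j+d)\cdot\frac{j+d}d\cdot\frac{g_{j+1}}{g_j}.
$$
Since $r_j=n_j(j+d)/d$, this proves \eqref{eq:curvature}.

The form $d!\det\Theta\,d\mu$ is the pull-back of the $d$-th power of the
Fubini--Study form under the map defined by $W_js$. Its integral is
$N_j^d\,\nu(W_js)\le N_j^d\,v$. We have $N_j\le2mr_j$ and $d^d/d!\le e^d$. Hence
\eqref{eq:curvature} gives
\begin{equation}\label{eq:mass}
 \int\Bigl(\frac{g_{j+1}}{g_j}\Bigr)^d d\mu\le\Bigl(\frac{2em}{j+1}\Bigr)^d v.
\end{equation}

Now $D_n=g_0^{r_n}\prod_{j<n}(g_{j+1}/g_j)^{r_n-r_j}$. The numbers
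$q_j=(r_n-r_j)/(d\,b_n)$, for $0\le j<n$, have sum $1$. By H\"older's inequality
and \eqref{eq:mass},
$$
 \log\int|W_ns|^{2/N_n}\le(1-\lambda)\log\int|s|^{2/m}
 +\lambda\sum_{j<n}q_j\log\Bigl(\Bigl(\frac{2em}{j+1}\Bigr)^dv\Bigr).
$$
Finally, $q_j\le2/n$ and $\sum_{j<n}\log(n/(j+1))\le n$. So the last sum is at
most $\log((2e^3m/n)^dv)$, and $2e^3<41$. Average over $\sigma$.
\end{proof}

To iterate this estimate, we must know that the new system again generates jets
of order proportional to its degree. The following condition ensures this.

\begin{definition}
Let $Y\subset\bP^N_{\Qb}$ be a variety, possibly singular, which is birational to
$X_{\Qb}$. Let $H$ be the hyperplane class. On a smooth model $Z$, the Jacobians
$W_1(z_{i_0},\dots,z_{i_d})$ of the coordinates are sections of $K_Z+(d+1)H$.
They define the Gauss map of $Y$. We choose $Z$ so that this map is a morphism,
and denote its free part by $J$. For a rational number $0<\theta\le1$, we call $Y$
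a {\it $\theta$-model} of $K$ if $J-(d+1+\theta)H$ is big.
\end{definition}

\begin{proposition}\label{prop:small}
Suppose that $K$ has a $\theta$-model. For every $\varepsilon>0$, there is a
stable system $s$ for $K$ with
$$
 \nu(s)\ge\theta^dH^d,\qquad
 a(s)\le\log\bigl((41/\theta)^d\,v\bigr)+\varepsilon.
$$
\end{proposition}
\begin{proof}
Let $\cS$ be the set of stable systems $s$ for which $P(s)-\theta H$ is big.
Every $s\in\cS$ has $\nu(s)\ge\theta^dH^d$.

We first show that $\cS$ is not empty. Since $K_Z+(d+1)H-J$ is effective,
$K_Z-\theta H$ is big. For a sufficiently divisible $m$, we can thus write
$mK_Z\sim m\theta H+A+E$ with $A$ very ample and $E$ effective. The free part of
$|mK_Z|$ is the sum of $m\theta H+A$ and an effective class. So a stable basis of
$P_m(K)$ belongs to $\cS$.

Let $s\in\cS$ have degree $m$ and free part $M$. For large and sufficiently
divisible $k$, the number $n=km\theta$ is an integer and $kM-nH$ has a nonzero
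section $u$ over $\Qb$. The $\Qb$-span of the stable system $s^{(k)}$ contains $u$
times every form of degree $n$ in the coordinates of $Y$. As $z^\beta$ runs through
the $r_n$ monomials of degree $n$ in $z_{i_0},\dots,z_{i_d}$, we have
$$
 W_n\bigl((uz^\beta)_\beta\bigr)=\pm\,u^{r_n}\,W_1(z_{i_0},\dots,z_{i_d})^{b_n}.
$$
We need this only when the right side is nonzero. In that case take the functions
$z_{i_a}/z_{i_0}$ as coordinates. The matrix of divided derivatives of the
monomials is then unitriangular, which proves the formula.

By multilinearity, these sections lie in the span of $s'=W_ns^{(k)}$. So $s'\ne0$,
and its free part is the sum of $b_nJ$ and an effective class. The ratio of $b_n$
to the degree of $s'$ is $\lambda=\theta/(d+1+\theta)$. Therefore
$$
 P(s')-\theta H=\bigl(P(s')-\lambda J\bigr)+\lambda\bigl(J-(d+1+\theta)H\bigr)
$$
is big, and $s'\in\cS$. By Lemma~\ref{lem:saturate} and
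Proposition~\ref{prop:wronskian},
$$
 a(s')\le(1-\lambda)\,a(s)+\lambda\log\bigl((41/\theta)^dv\bigr)+O(1/k).
$$
Since $\lambda>0$ is independent of $s$ and $k$, the infimum of $a$ on $\cS$ is at
most $\log((41/\theta)^dv)$.
\end{proof}

\section{Lower bounds for discriminants}

We now construct $\theta$-models with $\theta$ independent of the field. We use
the following consequence of effective base point freeness.

\begin{proposition}[cf.\ \cite{Ko2}, Th.~1.1 and Lem.~1.2]\label{prop:free}
There is an integer $m_1=m_1(d)$ with the following property. Let $L$ be a nef
and big divisor on a smooth projective $d$-dimensional variety $Z$ over $\Qb$,
such that $2L-K_Z$ is nef and big. Then $|m_1L|$ is free and embeds
$\operatorname{Proj}\bigoplus_jH^0(Z,jL)$.
\end{proposition}

Indeed, Koll\'ar's theorem gives a free multiple $D=bL$ with $b\ge2$ depending
only on $d$. The higher cohomology of $jD$ vanishes for $j\ge1$, so the Koszul
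complex shows that the section ring of $(d+1)D$ is generated in degree one.

\begin{lemma}\label{lem:surface}
There is an absolute constant $\theta>0$ such that every $K$ with $d=2$ has a
$\theta$-model with $H^2\ge v$.
\end{lemma}
\begin{proof}
We use standard facts on surfaces of general type (\cite{BHPV}, Chap.~III and
VII). Let $S$ be the minimal model over $\Qb$, so that $v=K_S^2$. The canonical
model $S_0$ has singular points of types $A_n$, $D_n$, $E_n$, and is embedded by
$|5K_S|$. By Noether's formula and Noether's inequality $p_g\le v/2+2$, the
number of $(-2)$-curves on $S$ is at most
\begin{equation}\label{eq:noether}
 h^{1,1}=10-8q+10p_g-v\le34v.
\end{equation}

Suppose that $Y$ is obtained from $S$ by contracting some $(-2)$-curves. Write the
image of $\Omega_Y^2$ in $\omega_S$ as $\fj_Y\,\omega_S$. If $Y$ is locally
$f(x,y,z)=0$, then $\fj_Y=(f_x,f_y,f_z)\cO_S$. If $H$ embeds $Y$, then the
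Jacobians of the coordinates generate $\fj_Y\,\cO_S(K_S+3H)$. Put
$Z_0=\sum_E\ord_E(\fj_{S_0})E$, where $E$ runs through the $(-2)$-curves. All its
coefficients are positive. The system $|16K_S-Z_0|$ has no fixed curve, so
\begin{equation}\label{eq:nef}
 16K_S-Z_0\ \text{ is nef.}
\end{equation}

\sn
{\it Cycles over the singular points.}
For the point $xy=z^{n+1}$ of type $A_n$, let $E_1,\dots,E_n$ be the exceptional
chain, and put $w(E_i)=\min(i,n+1-i)$. The orders of $x,y,z$ along $E_i$ are
$i,\ n+1-i,\ 1$.

For the point $x^2+y^2z+z^{n-1}=0$ of type $D_n$, let $E_1,\dots,E_{n-2}$ be the
long arm, with $E_{n-2}$ meeting the two remaining curves $E',E''$. Put
$w(E_i)=i$. The orders of $x,y,z$ along $E_i$ are $i+1,\ i,\ 2$.

In both cases $E_i$ has coefficient at least $w(E_i)$ in $Z_0$. By
\eqref{eq:nef}, the curves $E'$ and $E''$ have coefficient at least $(n-2)/2$.
Let $\bar w=\max_iw(E_i)$. For an integer $0\le h\le\bar w$, put
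$$
 B_h=\sum_i\min(w(E_i),h)\,E_i+\frac h2\,(E'+E''),
$$
omitting the last term in type $A$. Then $B_h\le Z_0$ and $B_h^2\ge-2h$. The
cycle $B_h$ has negative degree on the curves $E_i$ with $w(E_i)=h$, and degree
zero on all other $(-2)$-curves. In type $D$, the cycle
$B'=B_{\bar w}+(E'+E'')/2$ is at most $2Z_0$. It has negative degree on $E',E''$
and degree zero on the other $(-2)$-curves. Put $B'=0$ in type $A$.

\sn
{\it The model.}
At each point of type $A_n$ or $D_n$, put $h=\lceil n/136\rceil$ and take the
integral cycle
$$
 2\Bigl(B'+B_{\bar w}+\sum_{1\le j\le\bar w/h}B_{jh}\Bigr).
$$
The inner sum has at most $136$ terms. For each of the three types $E_n$, fix an
effective integral exceptional cycle of negative degree on all its components.
Let $Z_1$ be the sum of these cycles over the singular points. Then $Z_1\le cZ_0$
for an absolute integer $c$.

The divisor $16cK_S-Z_1$ has nonnegative degree on the $(-2)$-curves by
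construction, and on all other curves by \eqref{eq:nef}. So
Proposition~\ref{prop:free} applies to $L=(16c+1)K_S-Z_1$. The divisor $H=m_1L$
embeds the surface $Y$ obtained by contracting the $(-2)$-curves with
$Z_1\cdot E=0$. Since $H-K_S$ is nef, $H^2\ge v$. Moreover $m_2K_S-H$ is effective
for $m_2=m_1(16c+1)$.

\sn
{\it The Gauss map.}
The contracted curves form chains $G_1,\dots,G_k$ with $k\le h-1$, along which
$w$ increases by one at each step. Such a chain gives a point $xy=z^{k+1}$ of $Y$.
We may assume that $x$ has order $i$ along $G_i$. Near the chain, $x$ generates
$\cO_S(-\sum iG_i)$ except along one non-exceptional curve, which meets $G_k$ in
one point. At that point $y$ generates $\cO_S(-G_k)$. Hence
$\fj_Y\supset\cO_S(-\sum iG_i)$ near the chain. Also $i\le\min(w(G_i),h-1)$.

Let $B$ be the sum of the cycles $B_{h-1}$ over all points of types $A$ and $D$.
We have shown that $J-(K_S+3H-B)$ is effective. Since $h-1<n/136$, the bound
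\eqref{eq:noether} gives $B^2\ge-v/2$. Take $\theta=1/(4m_2)$. Then
$J-(3+\theta)H$ is the sum of $\frac34K_S-B$ and an effective class. The divisor
$\frac34K_S-B$ has positive degree on $K_S$ and self-intersection at least $v/16$.
So it is big.
\end{proof}

\begin{theorem}\label{thm:minkowski}
There are constants $c_d,t_d>0$, depending only on $d$, with the following
property. Suppose that $d\le2$, or that $K_X$ is ample. Then for $t\ge t_d$,
$$
 \delta_t(K)\ge c_d\,v(K)\bigl([F:\bQ]\log(t/t_d)+2\log|D_F|\bigr).
$$
\end{theorem}
\begin{proof}
The field $K$ has a $\theta$-model with $H^d\ge v$, where $\theta$ depends only on
$d$. For $d=2$ this is Lemma~\ref{lem:surface}. Otherwise $K_X$ is ample. Embed
$X$ by $H=m_1K_X$. Then $J=K_X+(d+1)H$, and we take $\theta=1/(2m_1)$.

Apply Proposition~\ref{prop:count} to the systems of
Proposition~\ref{prop:small}, with $\fa=\fd_F^{-m}$ (Lem.~\ref{lem:compare}), and
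let $\varepsilon\to0$. We obtain the inequality with $t_d=(41/\theta)^d$ and
$c_d=(d+1)\theta^d/2$.
\end{proof}

\begin{remark}\label{rem:open}
Every smooth projective model of $K$ is a $\theta$-model for some $\theta>0$. To
extend Theorems~\ref{thm:minkowski} and~\ref{thm:main} to all fields of general
type, it would suffice to find $\theta$-models for which $\theta$ and $H^d/v$ are
bounded below in terms of $d$. We do not know whether they exist when $d\ge3$.
\end{remark}

\section{Finiteness of fields with bounded discriminant}

We recall three theorems on varieties in characteristic zero.

\begin{proposition}[\cite{HM}, \cite{Ta}, following Tsuji]\label{prop:bounded}
There is an integer $m_0=m_0(d)$ such that $|m_0K_X|$ is birational for every
smooth projective variety $X$ of general type and dimension $d$. In particular,
its volume is at least $m_0^{-d}$.
\end{proposition}

A surjective morphism $g:Y\to T$ of smooth projective varieties with connected
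fibers is called {\it semistable} if the following holds. There is a simple normal
crossing divisor $\Delta\subset T$, outside which $g$ is smooth, such that
$g^*\Delta$ is a reduced simple normal crossing divisor. Moreover, in local
analytic coordinates adapted to these divisors, $g$ has the form
$y_i=\prod_{j\in I_i}x_j$, where the sets $I_i$ are disjoint and nonempty.

\begin{proposition}[\cite{ALT}, completing \cite{AK}]\label{prop:semistable}
A surjective morphism of projective varieties over $\Qb$ with geometrically
integral generic fiber becomes semistable after an alteration of the base and a
modification of the main component of the total space.
\end{proposition}

The {\it variation} of $g$ is the least transcendence degree over $\Qb$ of an
algebraically closed field over which the geometric generic fiber is birationally
defined \cite{Vi}.

\begin{proposition}[\cite{Ko1}]\label{prop:big}
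Let $g:Y\to T$ be semistable, with generic fiber of general type and variation
$\dim T$. Then $\omega_{Y/T}$ is big.
\end{proposition}

More precisely, Koll\'ar proves that $g_*\omega_{Y/T}^k$ is big for some $k>0$.
Since $g$ is flat, it follows that a power of $\omega_{Y/T}$, twisted by
$g^*A^{-1}$ with $A$ ample, has a nonzero section. As $\omega_{Y/T}$ is big on the
generic fiber, it is big.

We first bound the constant field and the geometric birational class.

\begin{lemma}\label{lem:moduli}
Let $K_1,K_2,\dots$ be fields of general type and transcendence degree $d$, with
$\deg K_i$ and $\delta_t(K_i)$ bounded. Embed their constant fields $F_i$ in
$\Qb$. Along a subsequence, the $F_i$ are all equal and the fields
$K_i\otimes_{F_i}\Qb$ are all isomorphic over $\Qb$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:bounded}, the numbers $[F_i:\bQ]$ and $|\log v(K_i)|$ are
bounded. Projecting the $m_0$-canonical image, we see that $K_i$ is the function
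field of a hypersurface of bounded degree in $\bP^{d+1}_{F_i}$. We may assume that
the degree is constant. The hypersurfaces are then points $b_i$, of bounded degree
over $\bQ$, of one projective space.

Let $B$ be a minimal closed subset over $\Qb$ containing infinitely many terms of
the sequence, and discard the other terms. Then $B$ is irreducible, and every
proper closed subset contains only finitely many terms. The generic hypersurface
over $B$ is geometrically integral. It is of general type: after resolving the
family and shrinking $B$, the $m_0$-canonical systems commute with base change.

By the definition of variation and Proposition~\ref{prop:semistable}, there are a
dominant generically finite morphism $B'\to B$, a dominant morphism $B'\to T$, and
a semistable $g:Y\to T$ of variation $\dim T$, such that the two families become
birational over $B'$. Here $T$ may be a point. All these data are defined over a
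number field. Lifting $b_i$ to $B'$, we obtain for large $i$ an extension
$L_i/F_i$ of bounded degree and a point $y_i\in(T\smallsetminus\Delta)(L_i)$, such
that $(K_i)_{L_i}$ is the function field of the fiber $Y_{y_i}$. Every proper
closed subset of $T$ contains only finitely many terms $y_i$.

Let $A$ be very ample on $T$, with basis $\alpha_0,\dots,\alpha_r$ and
corresponding absolute logarithmic height $h$. By Proposition~\ref{prop:big},
for some $m$ there are sections $\xi_1,\dots,\xi_l$ of
$\omega_{Y/T}^m\otimes g^*A^{-1}$ which define a birational map. The sheaf
$\omega_{Y/T}$ is a quotient of $\Omega^d_Y(\log g^*\Delta)$. By
Lemma~\ref{lem:denominator}, we may scale the $\xi_j$ so that the sections
$\alpha_k\xi_j$ are stable on every fiber over $T\smallsetminus\Delta$. We may
assume that they are defined over the same number field.

Let $y=y_i$ and $L=L_i$. Take homogeneous coordinates
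$\tau=(\tau_0,\dots,\tau_r)$ of $y$ in $L$, and let $\fb$ be the fractional ideal
they generate. Define a system $s=(s_j)$ on $Y_y$ by
$\alpha_k\xi_j|_{Y_y}=\tau_ks_j$. It defines a birational map for large $i$, and
all elements of $\fb s_j$ are stable.

We estimate $s$ at infinity. In a polydisc in which $g$ has the standard form,
$\omega_{Y/T}$ is generated by the product of the forms $dx_j/x_j$, with one $j$
omitted from each $I_k$, and of the forms $dx_j$ with $j\notin\bigcup I_k$. The
$d$ coordinates occurring here are injective on each smooth fiber. For $j\in I_k$,
the value $|x_j|$ lies between $1$ and the modulus of the $k$-th coordinate of the
base point. Let $\ell\ge0$ be a Weil function for $\Delta$. Covering $Y(\bC)$ by
finitely many such polydiscs, we get for every $\sigma:L\to\bC$
$$
 |\sigma\tau|^{2/m}\int_{(Y_y)_\sigma}|s|^{2/m}\le C\,(1+\ell(\sigma y))^d.
$$
The average of $\ell(\sigma y)$ is $O(1+h(y))$. By concavity of the logarithm,
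\begin{equation}\label{eq:height}
 a(s)+\frac{2\log N\fb}{m[L:\bQ]}\le-\frac2m\,h(y)+O\bigl(\log(2+h(y))\bigr),
\end{equation}
with a constant independent of $i$.

Put $e=[L:F_i]$. Apply Proposition~\ref{prop:count} to $\Nm s$ and the ideal
$\fa=N_{L/F_i}(\fb)\,\fd_{F_i}^{-me}$. By Lemma~\ref{lem:norm} and
\eqref{eq:height},
$$
 \delta_t(K_i)\ge(d+1)\,\nu(\Nm s)
 \Bigl(\frac{h(y_i)}m+\log|D_{F_i}|-O\bigl(\log(2+h(y_i))\bigr)\Bigr),
$$
and $\nu(\Nm s)\ge(me)^{-d}$. Hence $h(y_i)$ and $|D_{F_i}|$ are bounded. By
Northcott's theorem and the classical Hermite--Minkowski theorem, only finitely
many points $y_i$ and fields $F_i$ occur.
\end{proof}

It remains to count twisted forms. Here the difference between stable and integral
forms is essential.

\begin{lemma}\label{lem:twist}
Let $K_0$ be a field of general type with constant field $F$, and let $C>0$. Up to
isomorphism, only finitely many fields $K$ with constant field $F$ satisfy
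$\delta_t(K)\le C$ and $K_{\Qb}\simeq(K_0)_{\Qb}$ over $\Qb$.
\end{lemma}
\begin{proof}
The group $\Gamma=\Aut((K_0)_{\Qb}/\Qb)$ is finite \cite{Ma}. Let $F_1/F$ be a
finite Galois extension over which its elements are defined. Put
$K_1=(K_0)_{F_1}$, and let $\Gamma_1$ be the finite group $\Aut(K_1/F)$.

Identify $K_{\Qb}$ with $(K_0)_{\Qb}$. The action of $G_F=\Gal(\Qb/F)$ with fixed
field $K$ differs from the action with fixed field $K_0$ by a cocycle in $\Gamma$.
So it preserves $K_1$, and gives a continuous homomorphism $\rho:G_F\to\Gamma_1$
which determines $K$. Let $L$ be the fixed field of its kernel. Then
$F_1\subset L$, $[L:F]\le\#\Gamma_1$, and $K_L=(K_0)_L$.

Let $s$ be a stable basis of $P_m(K_0)$, where $m=m_0$. The group $\Gamma$ acts
faithfully on its span, by matrices over $F_1$. Choose a finite set $\Sigma$ of
primes of $F$, independent of $K$, outside which the following hold:

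\sn
$(\mathrm{a})$ The extension $F_1/F$ is unramified, and $K_0$ has a smooth
projective model $\cX_0$ with geometrically connected fibers.

\sn
$(\mathrm{b})$ The $s_i$ extend to $\cX_0$ and are linearly independent on every
geometric fiber.

\sn
$(\mathrm{c})$ The matrices of $\Gamma$ are integral, and only the identity is
congruent to $1$ modulo a prime.

\smallskip
Let $\fp\notin\Sigma$ be ramified in $L$, and let $\cO$ be a vertical prime of $K$
above $\fp$. Take a large finite Galois extension $L'/F$ containing $L$, and a
smooth vertical prime $\cO'$ of $K_{L'}$ above $\cO$. Let $\fP$ be the prime of
$L$ below $\cO'$. We claim that
\begin{equation}\label{eq:gain}
 s_i\in\fP\,\omega_{\cO/\cO_F}^{\otimes m}\,\cO'\quad\text{for all }i.
\end{equation}

Let $e$ be the ramification index of $\cO$ over $\fp$. If $e\ge2$, the claim
follows from Lemma~\ref{lem:compare}, because $1-1/e\ge1/2$ and $\fP^2$ divides
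$\fp$.

Suppose that $e=1$. Then $\cO_1=\cO'\cap K_L$ is a localization of
$\cO\otimes_{\cO_F}\cO_L$, and is smooth. If the claim fails, some $s_i$ generates
$(\Omega^d_{\cO_1/\cO_L})^{\otimes m}$. By properness there is a morphism
$\Spec\cO_1\to\cX_0\otimes\cO_L$. Its pull-back is surjective on $d$-forms, hence
on $1$-forms. So the residue field of $\cO_1$ is algebraic over that of its center.
The center is therefore the generic point of the fiber above $\fP$, and $\cO_1$ is
its local ring. By (b), the $s_i$ are linearly independent modulo $\fP$.

Take $\gamma\ne1$ in the inertia group of $\fP$ in $\Gal(L/F)$. It acts trivially
modulo $\fP$ on $\cO\otimes\cO_L$, and so on
$(\Omega^d_{\cO_1/\cO_L})^{\otimes m}$. By (a), it acts on the $s_i$ through the
element $\rho(\gamma)\ne1$ of $\Gamma$. This contradicts (c), and proves
\eqref{eq:gain}.

Since \eqref{eq:gain} holds for all $\cO'$ above $\cO$, it also holds for the
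conjugates of $s$ under $\Gal(K_L/K)$. Hence the members of $\Nm s$ lie in
$\fp\,\omega_{\cO/\cO_F}^{\otimes m[L:F]}$. Let $\ff$ be the product of the primes
outside $\Sigma$ which ramify in $L$. We can apply Proposition~\ref{prop:count} to
$\Nm s$ with $\fa=\ff^{-1}$. The number $a(s)$ is unchanged by extension of
constants, so it is independent of $K$. By Lemma~\ref{lem:norm}, the bound
$\delta_t(K)\le C$ gives a bound on $N\ff$.

Thus all the homomorphisms $\rho$ are unramified outside one finite set $\Sigma'$.
The Galois group $G_{F,\Sigma'}$ is small (\cite{HH}, Sect.~2), so it has only
finitely many continuous homomorphisms to $\Gamma_1$.
\end{proof}

\begin{theorem}\label{thm:hermite}
For any $d\ge1$ and $t,C>0$, there are up to isomorphism only finitely many fields
$K$ of general type and transcendence degree $d$ with $\deg K\le C$ and
$\delta_t(K)\le C$.
\end{theorem}
\begin{proof}
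Otherwise take an infinite sequence of such fields, pairwise non-isomorphic. The
subsequence given by Lemma~\ref{lem:moduli} contradicts Lemma~\ref{lem:twist}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $t>t_d$ and $C>0$. If $d\le2$, there are up to isomorphism only finitely many
fields $K$ of general type and transcendence degree $d$ with $\delta_t(K)\le C$.
For arbitrary $d$, the same holds among the function fields of smooth projective
varieties with ample canonical bundle.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:minkowski}, we have $\deg K\le C/(c_d\log(t/t_d))$. Now apply
Theorem~\ref{thm:hermite}.
\end{proof}

\begin{remark}
The restriction to general type cannot be dropped. For every other field the
definition gives $\delta_t(K)=0$, and there are infinitely many such fields for
each $d\ge1$.
\end{remark}

\section{Application to absolute Galois groups}\label{sec:app}

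Let $G_K$ be the absolute Galois group of $K$. For an open subgroup $U$, let
$\delta_t(U)$ be the logarithmic discriminant of its fixed field. In the following
statement, neither the index nor the ramification locus is prescribed.

\begin{theorem}
Let $K$ be of general type with $d\le2$, and let $t>t_d$ and $C>0$.

\sn
$(\mathrm{i})$ Only finitely many open subgroups $U$ of $G_K$ satisfy
$\delta_t(U)\le C$.

\sn
$(\mathrm{ii})$ Let $\mathbf{k}$ be an algebraically closed field with the
discrete topology. Up to isomorphism, only finitely many continuous irreducible
representations $\rho$ of $G_K$ over $\mathbf{k}$, of all finite dimensions
together, satisfy $\delta_t(\operatorname{Ker}\rho)\le C$.
\end{theorem}
\begin{proof}
(i) A finite extension $K'$ of $K$ is of general type. By
Theorem~\ref{thm:main}, only finitely many abstract fields $K'$ occur, so it
suffices to show that each admits finitely many embeddings of $K$. Let $F'$ be the
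constant field of $K'$, and $X'$ a smooth projective model. There are finitely
many embeddings $F\to F'$. An extension of one of them to $K$ is a dominant
rational map $X'\dashrightarrow X\otimes_FF'$. Since $X$ is of general type, there
are only finitely many such maps, by Kobayashi--Ochiai \cite{KO}.

\sn
(ii) By (i), only finitely many kernels occur. A finite group has finitely many
isomorphism classes of irreducible representations over $\mathbf{k}$.
\end{proof}

\end{document}
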